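# Embedded capillary minimal annuli in the ball: classification and the sharp angle for rigidity of the catenoid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the embedded minimal annuli in the unit ball that meet the sphere at a constant angle $\theta$, with no symmetry assumption. They are the centred catenoids and, for each $j\ge2$, an explicit one-parameter family with $j$-fold symmetry, along which the sharp bound $\theta<\pi/j$ holds. Hence catenoids are the only examples when $\theta\ge\pi/2$, and this threshold is optimal. Uniqueness of the critical catenoid is the endpoint case.

## 1. Introduction

Let $\mathbb B\subset\mathbb R^3$ be the closed unit ball. A *capillary minimal annulus* is a smooth minimal immersion $x:\Sigma\to\mathbb B$ of a compact annulus, with unit normal $\nu$, such that
$$|x|=1,\qquad \langle x,\nu\rangle=\cos\theta\qquad\text{on }\partial\Sigma$$
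for a constant $\theta$. Since $|x|^2$ is subharmonic, the interior lies in the open ball and $0<\theta<\pi$. The free boundary case is $\theta=\pi/2$.

If $\Sigma$ is embedded, its boundary curves bound disjoint discs in $\mathbb S^2$. These discs and $\Sigma$ bound a closed topological ball $\Omega$, and we take $\nu$ to point out of $\Omega$. Thus $\theta$ is the contact angle measured in the ring-shaped region $\mathbb B\setminus\Omega$.

### Previous results

Seo [Se] proved that an embedded free boundary minimal annulus is the critical catenoid if its boundary has two congruent components and a plane of symmetry. This followed work of Fraser–Schoen [FS], McGrath [Mc] and Kusner–McGrath [KM].

In 2026 Parise–Zhu [PZ] and, independently, Chodosh–Gianocca [CG] removed all symmetry assumptions and so proved the critical catenoid conjecture. Souam [So] showed that it suffices for each boundary curve to be embedded. These results concern the single angle $\theta=\pi/2$. They rest on the coordinate functions being Steklov eigenfunctions, which fails at other angles.

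Wente had asked whether all embedded capillary annuli in the ball are rotational. Fernández, Hauswirth and Mira [FHM] showed that they are not. For each $j\ge2$ they constructed a family of capillary minimal annuli with $j$-fold symmetry, foliated by spherical curvature lines, and proved that the members close to a catenoid are embedded. They also showed that the critical catenoid is the only embedded free boundary minimal annulus with such a foliation. To my knowledge, no classification was known for any $\theta\ne\pi/2$.

### New results

**Theorem 1.** *An embedded capillary minimal annulus in $\mathbb B$ with $\theta\ge\pi/2$ is the intersection of $\mathbb B$ with a catenoid centred at the origin. This fails for every $\theta<\pi/2$ sufficiently close to $\pi/2$.*

This follows from a complete classification. The annuli $\mathcal A_{j,k}$ below are defined by elliptic functions of modulus $k$ in Section 6. They belong to the class studied in [FHM].

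**Theorem 2.** *Up to $O(3)$, the embedded capillary minimal annuli in $\mathbb B$ are exactly:*

1. *the intersections of $\mathbb B$ with centred catenoids of neck radius less than $1$;*
2. *the annuli $\mathcal A_{j,k}$, for integers $j\ge2$ and $0<k<1$.*

*Each $\mathcal A_{j,k}$ is foliated by spherical curvature lines, the middle one being planar, and has a prismatic symmetry group of order $4j$. Its contact angle satisfies*
$$\theta<\frac\pi j,\qquad \lim_{k\to1}\theta=\frac\pi j .$$

The proof does not use Steklov eigenvalues or the results of [FS, PZ, CG]. We attach to $\Sigma$ a Hill equation with holomorphic potential. Embeddedness gives a positivity property of its periodic and antiperiodic solutions (Section 3). This forces a reflection symmetry (Section 4) and allows at most one spectral gap (Sections 5 and 7).

Some ingredients have precedents. The forms $J_\varepsilon$ below are a version of Sklyanin's boundary matrices [Sk], used for the sinh-Gordon equation by Kilian–Smith [KS]. Lemma 6 adapts the two-piece and half-space intersection properties of [LM, NZ], using a two-point function in the spirit of [Br]. An analogous classification for planar Serrin bands appears in [SB].

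### Results used

**(T1)** (Kneser [Kn].) Each of the two closed regions bounded by a smooth simple closed curve in $\mathbb S^2$ contains a round disc whose boundary is an osculating circle of the curve.

**(T2)** (Floquet theory [MW].) Let $q$ be real, smooth and periodic, and let $R(\lambda)$ be the monodromy of $\psi''+(q+\lambda)\psi=0$. The spectrum $\{\lambda\in\mathbb R:|\operatorname{tr}R|\le2\}$ is a half-line $[e_0,\infty)$ with some open intervals, the gaps, removed. All zeros of $(\operatorname{tr}R)^2-4$ are real. The point $e_0$ and the ends of the gaps are simple zeros, and the others are double.

If there is no gap, $q$ is constant (Borg [Bo]). If there is exactly one, then after translating and scaling the variable (Hochstadt [Ho]),
$$q=q_{k,\eta}:=2\operatorname{dn}^2(\cdot,k)-1-k'^2+\eta,\qquad 0<k<1,\quad k'^2=1-k^2,\quad \eta\in\mathbb R.$$

**(T3)** (Lamé's equation [MW, WW].) The potential $q_{k,\eta}$ has period lattice $\Lambda=2K\mathbb Z+2iK'\mathbb Z$ and double poles at $iK'+\Lambda$. Its spectrum is $[e_0,e_1]\cup[e_2,\infty)$, where
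$$(e_0,e_1,e_2)=(-\eta,\ k'^2-\eta,\ 1-\eta).$$
Let $R_0$ be the monodromy over $2K$. Then $\operatorname{tr}R_0$ decreases strictly from $2$ to $-2$ on $[e_0,e_1]$, and $e_1,e_2$ are the two smallest zeros of $2+\operatorname{tr}R_0$. All solutions are meromorphic on $\mathbb C$, with local exponents $-1$ and $2$ at the poles of $q$.

**(T4)** ([FHM, Theorem 8.1].) For each $j\ge2$ there is an embedded capillary minimal annulus in $\mathbb B$ whose symmetry group is prismatic of order $4j$. We use this only to start the continuity argument showing that every $\mathcal A_{j,k}$ is embedded.

## 2. The Hill equation of a capillary annulus

In this section $\Sigma$ need only be immersed. Parametrize it conformally by $z=t+iy$, with $|y|\le\ell$ and $t\in\mathbb R/\tau\mathbb Z$. Put $\Gamma_\varepsilon=\{y=\varepsilon\ell\}$ for $\varepsilon=\pm1$. The operators $\Delta$ and $\nabla$ refer to the flat coordinates.

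The boundary curves are curvature lines, by Joachimsthal's theorem. So the Hopf differential is a real constant multiple of $dz^2$. It is nonzero, since an annulus cannot cover a flat disc. After scaling $z$ and choosing the sign of $\nu$, we have $x_t=vT$ and $x_y=vE$ with $v=e^w$, where the orthonormal frame $(T,E,\nu)$ satisfies
$$
\begin{aligned}
T_t&=-w_yE-\nu/v,& E_t&=w_yT,&\nu_t&=T/v,\\
T_y&=w_tE,& E_y&=-w_tT+\nu/v,&\nu_y&=-E/v .
\end{aligned}\tag{1}
$$
The compatibility condition is $\Delta w=v^{-2}$, and $v$ determines $x$ up to an isometry of $\mathbb R^3$. Rescaling $(z,x,v)\mapsto(rz,r^2x,rv)$ preserves (1).

For immersed annuli we define $\theta$ using this $\nu$. Lemma 5 shows that this agrees with the convention of the introduction. Write $c=\cos\theta$, $s=\sin\theta$ and $h=\langle x,\nu\rangle$. From (1),
$$\Delta h=-\frac{2h}{v^2},\qquad |\nabla h|^2=\frac{|x|^2-h^2}{v^2},\qquad h_{ty}+w_yh_t+w_th_y=0.\tag{2}$$
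On $\Gamma_\varepsilon$,
$$x=c\nu+\varepsilon sE,\qquad \varepsilon s\,w_y=v-\frac cv,\qquad \varepsilon h_y=-\frac sv .\tag{3}$$
The second identity is the $t$-derivative of the first.

Define
$$q=-v_{zz}/v,\qquad m=(h-c)v .$$
The equation $\Delta w=v^{-2}$ implies that $q$ is holomorphic. By (2),
$$v_{ty}=2v\operatorname{Im}q,\qquad m_{ty}=2m\operatorname{Im}q,\qquad m|_{\partial\Sigma}=0.\tag{4}$$

Let $V_\lambda$ be the two-dimensional space of holomorphic solutions of
$$\psi''+(q+\lambda)\psi=0$$
on the strip $|y|\le\ell$. Let $u_1,u_2$ be the basis with Cauchy data $(1,0)$ and $(0,1)$ at $z=0$. For the column vector $u=(u_1,u_2)^{\mathsf T}$ write $u(z+\tau)=R(\lambda)u(z)$, so that $\det R=1$. A solution has *multiplier* $\rho$ if $\psi(z+\tau)=\rho\psi(z)$. It is *periodic* if $\rho=1$ and *antiperiodic* if $\rho=-1$.

For holomorphic functions $\psi,\chi$ on the strip put
$$M_t(\psi,\chi)=-\int_{-\ell}^{\ell}m\,(\psi\bar\chi)_y\,dy,\qquad \mathcal I(\psi)=\int_0^\tau\!\!\int_{-\ell}^{\ell}m|\psi|^2\,dy\,dt .$$
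Integration by parts and (4) give Green's identity
$$\frac d{dt}M_t(\psi,\chi)=-i\int_{-\ell}^{\ell}m\Big[(\psi''+q\psi)\bar\chi-\psi\,\overline{(\chi''+q\chi)}\Big]dy.\tag{5}$$

To $\psi\in V_\lambda$ associate $a=\psi/\sqrt v$ and $b=2\sqrt v\,(\psi'-w_z\psi)$. They satisfy
$$
\begin{aligned}
a_t&=-\tfrac i2w_ya+\tfrac1{2v}b,& b_t&=\tfrac i2w_yb-\big(2\lambda v+\tfrac1{2v}\big)a,\\
a_y&=\tfrac i2w_ta+\tfrac i{2v}b,& b_y&=-\tfrac i2w_tb-i\big(2\lambda v-\tfrac1{2v}\big)a .
\end{aligned}\tag{6}
$$
For $\psi\in V_\lambda$ and $\chi\in V_{\bar\lambda}$ define, at a point of $\Gamma_\varepsilon$,
$$J_\varepsilon(\psi,\chi)=b_\psi\bar b_\chi+(1+4c\lambda)a_\psi\bar a_\chi-2i\varepsilon s\lambda\,(b_\psi\bar a_\chi-a_\psi\bar b_\chi).$$
On $\Gamma_\varepsilon$ also put
$$g=ca-i\varepsilon sb,\qquad Q_\varepsilon(\psi)=\int_0^\tau\big(|g|^2-|a|^2\big)\frac{dt}v .$$

**Lemma 3.** *(a) On $V_\lambda\times V_{\bar\lambda}$ the forms $J_\varepsilon$ and $M=M_t$ do not depend on $t$, and*
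$$J_1-J_{-1}=16\lambda^2M.\tag{7}$$
*(b) If $\lambda$ is real and $\psi\in V_\lambda$ has a multiplier of modulus one, then*
$$16s\lambda^2\,\mathcal I(\psi)=Q_1(\psi)+Q_{-1}(\psi).\tag{8}$$

*Proof.* The form $M_t$ is independent of $t$ by (5). In the bases $u_1,u_2$ the matrices of $J_\varepsilon$ and $M$ are entire in $\lambda$ and Hermitian for real $\lambda$. So we may take $\lambda$ real and $\chi=\psi$. Put
$$f=|a|^2,\qquad F=|a|^2+|b|^2,\qquad Z=\operatorname{Re}(\bar ab)\,T+\operatorname{Im}(\bar ab)\,E+f\nu.$$
Equations (1) and (6) give
$$df=\langle Z,d\nu\rangle,\qquad dF=-4\lambda\langle Z,dx\rangle,\qquad dZ=-2\lambda f\,dx+\tfrac12F\,d\nu.\tag{9}$$

By (3), the function $\Xi=F+4\lambda\langle x,Z\rangle-2\lambda(h-c)F$ equals $J_\varepsilon(\psi,\psi)$ on $\Gamma_\varepsilon$. By (9),
$$d\Xi=8\lambda^2\big((h-c)\langle Z,dx\rangle-f\langle x,dx\rangle\big).$$
Hence $\Xi_t=0$ on the boundary, and $\Xi_y=8\lambda^2\big(|\psi|^2m_y-m(|\psi|^2)_y\big)$. Integrating in $y$ proves (a).

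From (9) we also get $\Delta F=16\lambda^2v^2f$ and $v^2\Delta f=F-2f$. Applying Green's formula twice, with (2) and (3),
$$16\lambda^2\mathcal I(\psi)=\iint(h-c)\Delta F=\sum_\varepsilon\int_{\Gamma_\varepsilon}\big(s(|b|^2-|a|^2)+2\varepsilon c\operatorname{Im}(\bar ab)\big)\frac{dt}v.$$
The bracket equals $(|g|^2-|a|^2)/s$. ∎

We identify the forms with their matrices in the bases $u_1,u_2$. The change of variables $(\psi,\psi')\mapsto(a,b)$ has determinant $2$, so
$$\det J_\varepsilon=-4P,\qquad P(\lambda)=4s^2\lambda^2-4c\lambda-1 .$$
The roots of $P$ are
$$\lambda_-=-\frac1{2(1+c)},\qquad\lambda_+=\frac1{2(1-c)}.\tag{10}$$

Put $\mu=2s^2\lambda-c$, so that $\mu(\lambda_\pm)=\pm1$. On $\Gamma_\varepsilon$ consider the operator $\mathcal L=v^2-2i\varepsilon sv\,\partial_t$, which is symmetric in $L^2(dt/v)$. From (3) and (6),
$$\mathcal La=g,\qquad(\mathcal L^2-1)a=2v^2(\mathcal L+\mu)a.\tag{11}$$
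For real $\lambda$ one has
$$s^2J_\varepsilon(\psi,\psi)=|a|^2+|g|^2+2\mu\operatorname{Re}(\bar ag).$$
Thus $J_\varepsilon(\lambda_\pm)$ is positive semidefinite of rank one. Its kernel consists of the solutions with $\mathcal La=\mp a$ on $\Gamma_\varepsilon$. Such a solution has $Q_\varepsilon=0$ and multiplier
$$\exp\!\big(-\tfrac{i\varepsilon}2(l_\varepsilon\pm l^*_\varepsilon)\big),\qquad\text{where}\quad l_\varepsilon=\frac1s\int_{\Gamma_\varepsilon}v\,dt,\quad l_\varepsilon^*=\frac1s\int_{\Gamma_\varepsilon}\frac{dt}v.\tag{12}$$

We say that $\Sigma$ has **property (H)** if the following two conditions hold.

- **(H1)** If $\lambda\neq0$ and $0\ne\psi\in V_\lambda$ is periodic or antiperiodic, then $\lambda$ is real and $\mathcal I(\psi)>0$.
- **(H2)** At $\lambda_+$ and at $\lambda_-$, the forms $J_1$ and $J_{-1}$ have different kernels.

**Lemma 4.** *If $h>c$ in the interior, then (H) holds.*

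*Proof.* Here $m>0$ in the interior, so $\mathcal I$ is positive. Integrating (5) over a period gives $(\lambda-\bar\lambda)\mathcal I(\psi)=0$, which proves (H1). A common kernel vector in (H2) would have $\mathcal I=0$ by (8) and (12). ∎

## 3. Embedded annuli have property (H)

In this section $\Sigma$ is embedded. Let $D_\varepsilon\subset\mathbb S^2\cap\Omega$ be the disc bounded by $\Gamma_\varepsilon$, and let $n$ be its outward conormal in $\mathbb S^2$.

**Lemma 5.** *The normal in (1) points out of $\Omega$.*

*Proof.* In this proof let $\nu$ be the outward normal, and let $c,s$ refer to it. Along the boundary $\nu=cx+sn$, and the outward conormal of $\Sigma$ is $sx-cn$. Write $\nu_t=\kappa x_t$, so that $\kappa=\pm v^{-2}$. The geodesic curvature $k_g$ of $\partial D_\varepsilon$ satisfies
$$\kappa=c+sk_g.\tag{13}$$

By (T1), $D_1$ contains a round disc that osculates $\Gamma_1$ at some point $p$. Let $\rho$ be its radius. Then $k_g(p)=\cot\rho$, and its centre is $e=\cos\rho\,x(p)-\sin\rho\,n(p)$. The harmonic function $\langle x,e\rangle$ is at most $\cos\rho$ on $\partial\Sigma$, so it attains its maximum over $\Sigma$ at $p$. Therefore
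$$0\le\langle sx-cn,e\rangle=\kappa(p)\sin\rho ,$$
and $\kappa=v^{-2}$. ∎

**Lemma 6.** *If $c\ge0$, then $h>c$ in the interior.*

*Proof.* **Step 1.** *For every unit vector $e$ and every $d<0$, the set $\Omega\cap\{\langle\cdot,e\rangle>d\}$ is connected.*

Suppose it splits into two nonempty relatively open parts. Choose $\gamma\in(d,0)$ so that both parts meet $\{\varphi>0\}$, where $\varphi=\langle\cdot,e\rangle-\gamma$. Their intersections with $\{\varphi\ge0\}$ are disjoint compact sets. Hence the function
$$\frac{|X-Y|^2}{\varphi(X)\varphi(Y)},$$
with $X$ in the first part, $Y$ in the second and $\varphi(X),\varphi(Y)>0$, attains a minimum $C>0$.

At a minimizing pair put $r=|X-Y|$ and $\mathbf u=(Y-X)/r$. The vectors
$$n_X=e+2\varphi(X)\mathbf u/r,\qquad n_Y=e-2\varphi(Y)\mathbf u/r$$
are positive multiples of the negative gradients. So they lie in the outward normal cones of $\Omega$ at $X$ and $Y$. They have squared length $1+4/C$, and the reflection $\varrho$ in $\mathbf u^\perp$ exchanges them.

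If $|X|=1$, then $2\langle Y-X,X\rangle\le-r^2$, so $\langle n_X,X\rangle\le\gamma<0$. But the normal cone at such a point is generated by $X$, or by $X$ and $\nu$, and $\langle\nu,X\rangle=c\ge0$. This is a contradiction. Hence $X$, and likewise $Y$, is an interior point of $\Sigma$, and $\varrho$ maps $T_X\Sigma$ to $T_Y\Sigma$.

The function $|X-Y|^2-C\varphi(X)\varphi(Y)$ has a local minimum on $\Sigma\times\Sigma$ at this pair. For $U,U'\in T_X\Sigma$ we have
$$\langle e,U\rangle=-2\varphi(X)\langle\mathbf u,U\rangle/r,\qquad \langle e,\varrho U'\rangle=-2\varphi(Y)\langle\mathbf u,U'\rangle/r .$$
So its Hessian in the direction $(U,\varrho U')$ equals
$$2|U-U'|^2+B_1(U)+B_2(U'),$$
where $B_1,B_2$ are nonzero multiples of the two second fundamental forms.

Both forms are trace-free, so taking $U'=U$ gives $B_2=-B_1$. Taking $U'=(1+\delta)U$ with small $\delta$ of either sign then gives $B_1=0$. This is impossible, because $\Sigma$ has no umbilics.

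**Step 2.** Suppose $h$ attains its minimum $d$ at an interior point $p$. Then $x(p)=de$ with $e=\nu(p)$. Also $0\le h_{yy}(p)=-1-d/v^2$, so $d<0$. Put $\varphi=\langle\cdot,e\rangle-d$. By (1), near $p$ the $y$-curve through $p$ lies in $\{\varphi>0\}$ and the $t$-curve lies in $\{\varphi<0\}$, apart from $p$ itself.

By Step 1, the $y$-arc closes up to a loop $\sigma_1\subset\Omega$ on which $\varphi>0$ except at $p$. By the maximum principle, each component of $\Sigma\cap\{\varphi<0\}$ reaches $\partial\Sigma$. So we can continue both ends of the $t$-arc to $\partial\Sigma$ and join them outside the ball. This gives a loop $\sigma_2$ that avoids the interior of $\Omega$ and on which $\varphi<0$ except at $p$.

Pushing $\sigma_2$ in the direction $-e$ separates the two loops by a plane. Therefore pushing $\sigma_2$ slightly off $\Omega$, in the direction $+e$ near $p$, produces a loop with linking number $\pm1$ with $\sigma_1$. This is impossible, since $\sigma_1$ is contractible in $\Omega$.

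So $h$ attains its minimum only on the boundary. ∎

**Proposition 7.** *Every embedded capillary minimal annulus has property (H).*

*Proof.* By Lemmas 4 and 6 we may assume $c<0$. We first prove
$$l^*_\varepsilon<l_\varepsilon<2\pi<l_\varepsilon+l_\varepsilon^*.\tag{14}$$
Note that $sl_\varepsilon$ is the length of $\Gamma_\varepsilon$, and $sl^*_\varepsilon$ is the integral of $\kappa$ with respect to arc length.

By (13), $k_g>\kappa/s$. Gauss–Bonnet on $D_\varepsilon$ then gives $l^*_\varepsilon<2\pi$.

Also $k_g>\cot(\pi-\theta)>0$. By (T1), applied to the complement of $D_\varepsilon$, the disc $D_\varepsilon$ lies in a round disc of radius less than $\pi-\theta<\pi/2$. A simple locally convex closed curve in an open hemisphere is convex. Crofton's formula now shows that $\Gamma_\varepsilon$ has length less than $2\pi s$, so $l_\varepsilon<2\pi$.

The curvature of $\Gamma_\varepsilon$ in $\mathbb R^3$ is $\sqrt{1-2c\kappa+\kappa^2}/s<(1+\kappa)/s$. Fenchel's theorem gives $l_\varepsilon+l^*_\varepsilon>2\pi$.

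Finally, by (2) and (3),
$$\Delta\log\big(v(1+h)\big)=\frac{1-|x|^2}{v^2(1+h)^2},\qquad \varepsilon\,\partial_y\log\big(v(1+h)\big)=\frac{v-1/v}s\quad\text{on }\Gamma_\varepsilon.$$
Hence $\sum_\varepsilon(l_\varepsilon-l^*_\varepsilon)>0$. By (12), $\operatorname{tr}R(\lambda_-)=2\cos\frac12(l_\varepsilon-l_\varepsilon^*)$ for both values of $\varepsilon$. The two differences lie in $(-2\pi,2\pi)$, so they have the same absolute value. Both are therefore positive, which proves (14).

By (14), the multipliers (12) for $\varepsilon=1$ and $\varepsilon=-1$ have imaginary parts of opposite signs. This proves (H2).

For (H1), fix $\varepsilon$ and regard $Q_\varepsilon$ as the Hermitian form $\langle(\mathcal L^2-1)a,\tilde a\rangle$ in $L^2(dt/v)$. The eigenvalues of $\mathcal L$ are
$$(l_\varepsilon+4\pi p)/l^*_\varepsilon,$$
with $p\in\mathbb Z$ on periodic functions and $p\in\mathbb Z+\frac12$ on antiperiodic functions. By (14), no periodic eigenvalue and at most one antiperiodic eigenvalue lies in $[-1,1]$. So $Q_\varepsilon$ is positive definite on periodic functions. On antiperiodic functions it has no two-dimensional nonpositive subspace.

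By (11), $\mu a=(\mathcal L^2-1)a/(2v^2)-\mathcal La$, and the operator on the right is symmetric with respect to $Q_\varepsilon$. Hence, if $\psi\in V_\lambda$ and $\tilde\psi\in V_{\tilde\lambda}$ are both periodic or both antiperiodic,
$$\big(\lambda-\overline{\tilde\lambda}\,\big)\,Q_\varepsilon(\psi,\tilde\psi)=0.\tag{15}$$

For $\psi\in V_0$, (9) shows that
$$Z-\tfrac12F\nu=\operatorname{Re}(\bar ab)T+\operatorname{Im}(\bar ab)E+\tfrac12(|a|^2-|b|^2)\nu$$
is a constant vector. As a function of $(a,b)$ this is the Hopf map. It takes every value in $\mathbb R^3$ and determines $\psi$ up to a phase. Since the frame is periodic, every $\psi\in V_0$ has a multiplier, so $R(0)=\pm I$.

Moreover $Q_\varepsilon(\psi)$ is a linear function of this vector. So $Q_\varepsilon$ is not positive definite on $V_0$, and $V_0$ must consist of antiperiodic functions. Then $Q_\varepsilon$ cannot vanish identically on $V_0$, so $Q_\varepsilon(\psi_0)<0$ for some $\psi_0\in V_0$.

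By (15), a nonzero antiperiodic solution with $\lambda\ne0$ is $Q_\varepsilon$-orthogonal to $\psi_0$, and therefore has $Q_\varepsilon>0$. Thus $Q_{\pm1}(\psi)>0$ for every $\psi$ as in (H1). Now (15) shows that $\lambda$ is real, and (8) gives $\mathcal I(\psi)>0$. ∎

## 4. Reflection symmetry

On $V_\lambda\times V_{\bar\lambda}$ put $W_t(\psi,\chi)=-i(\psi'\bar\chi-\psi\overline{\chi'})(t)$ for real $t$, and let $W=W_0$. Its matrix is $\left(\begin{smallmatrix}0&i\\-i&0\end{smallmatrix}\right)$.

Write $\lambda=\xi^2$ with $\operatorname{Re}\xi\ge0$. Let $C_n$ be the circle in the $\lambda$-plane given by $2\ell|\xi|=(n+\frac14)\pi$. On these circles $|\cosh2\ell\xi|$ and $|\sinh2\ell\xi|$ are uniformly comparable to $e^{2\ell\operatorname{Re}\xi}$.

**Proposition 8.** *Assume (H). Then $q$ is real on the real axis and $v(t,-y)=v(t,y)$. Moreover*
$$M=NW,\qquad J_\varepsilon=S+\varepsilon AW,\qquad A=8\lambda^2N,$$
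*where the function $N$ and the symmetric matrix $S$ are entire and are real for real $\lambda$. The function $N$ has order at most $1/2$. It is nonzero at $\lambda_\pm$ and positive at every nonzero root of $(\operatorname{tr}R)^2=4$. On $C_n$,*
$$A=4s\lambda\cosh(2\ell\xi)\,\big(1+O(|\xi|^{-1})\big).\tag{16}$$

*Proof.* **Step 1: asymptotics.** Fix $t$. The functions $Y(y)=\psi(t+iy)$ and $\tilde Y(y)=\overline{\chi(t+iy)}$ solve $Y''=(\lambda+q)Y$ and $\tilde Y''=(\lambda+\bar q)\tilde Y$. By the standard large-parameter asymptotics [Na, §4], each equation has a basis satisfying
$$Y_\pm=e^{\mp\xi y}\big(1+O(|\xi|^{-1})\big),\qquad Y_\pm'=\mp\xi e^{\mp\xi y}\big(1+O(|\xi|^{-1})\big),$$
uniformly for $|y|\le\ell$ and $\operatorname{Re}\xi\ge0$.

In these bases $W_t=-(Y\tilde Y)'(0)$ has matrix $\operatorname{diag}(2\xi,-2\xi)+O(1)$. The entries of $J_\varepsilon$ are
$$-4\varepsilon s\lambda\,(Y\tilde Y)'(\varepsilon\ell)+O\big(|\lambda|e^{2\ell\operatorname{Re}\xi}\big).$$
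By (7), in these bases and on $C_n$,
$$M=\frac{s\cosh2\ell\xi}{2\lambda}\big(W_t+O(1)\big).\tag{17}$$
In particular $M\not\equiv0$.

**Step 2.** *Near each $\lambda_0\in\mathbb C$, the matrix $M$ is a power of $\lambda-\lambda_0$ times an invertible holomorphic matrix.*

At $\lambda_\pm$, the forms $J_1$ and $J_{-1}$ have rank one and different kernels, by (H2). So $M$ is invertible there.

Suppose $\lambda_0\ne0$ and $\operatorname{tr}R(\lambda_0)=\pm2$. By (H1), $\lambda_0$ is real. Let $0\neq\chi\in V_{\lambda_0}$ have multiplier $\pm1$. Solve $\phi''+(q+\lambda_0)\phi=-\chi$ and put $\tilde\phi=\pm\phi(\cdot+\tau)-\phi\in V_{\lambda_0}$. Integrating (5) gives
$$M(\tilde\phi,\chi)=i\,\mathcal I(\chi)\ne0.\tag{18}$$
The kernel of $M(\lambda_0)$ is invariant under translation by $\tau$. If it were nonzero, it would contain such a $\chi$. Hence $M(\lambda_0)$ is invertible.

In the remaining cases $P(\lambda_0)\ne0$, and either $\lambda_0=0$ or $R(\lambda_0)$ has distinct eigenvalues. Put $G=J_1J_{-1}^{-1}$. Then $\det G=1$. Also $G$ commutes with $R$, because $R(\lambda)J_\varepsilon R(\bar\lambda)^*=J_\varepsilon$. Write
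$$16\lambda^2MJ_{-1}^{-1}=G-I=(\lambda-\lambda_0)^rH,\qquad r\ge0,\quad H(\lambda_0)\ne0.$$
From $\det G=1$ we get $\operatorname{tr}H=-(\lambda-\lambda_0)^r\det H$. So if $H(\lambda_0)$ were singular, it would be nilpotent.

But $H(\lambda_0)$ is diagonalizable. Either it commutes with a matrix with distinct eigenvalues, or $\lambda_0=0$ and it is a Hermitian matrix times the positive definite matrix $J_{-1}(0)^{-1}$. Hence $H(\lambda_0)$ is invertible, which completes Step 2.

**Step 3: Liouville's theorem.** By Step 2, $\det M=-N^2$ for an entire function $N$, and $M/N$ is entire. Like the entries of $M$, the function $N$ has order at most $1/2$.

By (17), on each large circle $C_n$,
$$N=\pm\frac{s\cosh2\ell\xi}{2\lambda}\big(1+O(|\xi|^{-1})\big),$$
and $M/N=\pm W_t+O(1)$ in the bases of Step 1.

Now pass to the bases with Cauchy data $(1,0)$ and $(0,1)$ at $t$. Their coefficients in the bases of Step 1 are $O(1)$ and $O(|\xi|^{-1})$ respectively. So on $C_n$ the $(1,1)$ entry of $M/N\mp W_t$ is bounded and the other entries tend to zero. By the maximum principle and Liouville's theorem, the matrix $M/N$ is constant in $\lambda$.

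The sign is therefore the same for all large $n$, and we choose $N$ to make it $+$. This gives (16), and for every $t$,
$$M(\psi,\chi)=N(\lambda)\big(W_t(\psi,\chi)+\gamma(t)\psi(t)\overline{\chi(t)}\big)$$
with a smooth function $\gamma$. The left side does not depend on $t$. Differentiating,
$$(\gamma'-2\operatorname{Im}q)\psi\bar\chi+\gamma\,(\psi'\bar\chi+\psi\overline{\chi'})=0$$
for all Cauchy data. Hence $\gamma=0$, $q$ is real on $\mathbb R$, and $M=NW$.

**Step 4.** Split $J_\varepsilon=S_\varepsilon+A_\varepsilon W$ with $S_\varepsilon$ symmetric. By (7), $S_1=S_{-1}=:S$ and $A_1-A_{-1}=16\lambda^2N$. Since $\det J_\varepsilon=\det S-A_\varepsilon^2$ does not depend on $\varepsilon$, we get $A_1=-A_{-1}=8\lambda^2N$. Reality for real $\lambda$ holds because $J_\varepsilon$ is Hermitian.

In the situation of (18), the usual Green identity on the real axis gives $W(\tilde\phi,\chi)=i\int_0^\tau|\chi|^2dt$. So $N(\lambda_0)>0$.

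For $\psi\in V_0$, (9) shows that $|a|^2+|b|^2$ is constant on the strip, and it equals $S(0)(\psi,\psi)$. Therefore
$$v(z)=\max\{|\psi(z)|^2:\ S(0)(\psi,\psi)=1\}=u(z)^*S(0)^{-1}u(z).\tag{19}$$
Since $S(0)$ is real and $u(\bar z)=\overline{u(z)}$, the function $v$ is even in $y$. ∎

## 5. The zeros of $N$

**Proposition 9.** *Assume (H). Then*
$$N(\lambda)=N(0)\prod_n(1+\lambda/r_n),\qquad N(0)>0,\quad r_n>0 .$$
*The zeros of odd order of $A^2-4P$ are exactly $e_0$ and the ends of the gaps. Also $A>-2\sqrt P$ on $[\lambda_+,\infty)$.*

*Proof.* **Step 1.** We have $RSR^{\mathsf T}=S$ and $\det S=A^2-4P$. Where $(\operatorname{tr}R)^2\ne4$, the symmetric matrices invariant under $R$ form a line. Hence
$$S=\phi(\lambda)\,(R-R^{-1})\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad A^2-4P=\phi^2\big(4-(\operatorname{tr}R)^2\big).\tag{20}$$
Here $\phi\not\equiv0$ is meromorphic, real on $\mathbb R$, and finite where $(\operatorname{tr}R)^2\ne4$. With (T2), this proves the statement about zeros of odd order. It also shows that $A^2\ge4P$ on the spectrum and $A^2\le4P$ in the gaps.

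**Step 2: the inequality.** Let $\lambda\ge\lambda_+$ lie in the spectrum. Then $A$ has no zero between $\lambda$ and the next root of $(\operatorname{tr}R)^2=4$, and it is positive at that root. So $A(\lambda)>0$. By (12), $\lambda_+$ lies in the spectrum, so in particular $A(\lambda_+)>0$.

Now let $\lambda>\lambda_+$ lie in a gap, and suppose $A=-2\sqrt P$ there. By (20), $S=0$, so $J_1=AW$ with $A<0$. Consider the periodic function $\sigma=\operatorname{Im}(\bar u_1u_2)$. On the real axis $\sigma=0$ and $\sigma_y=1$. For $z_0\in\Gamma_1$, the solution $\psi=u_1(z_0)u_2-u_2(z_0)u_1$ vanishes at $z_0$. Hence
$$0<|b(z_0)|^2=J_1(\psi,\psi)=2A\,\sigma(z_0),$$
and $\sigma<0$ on $\Gamma_1$.

In the strip $0<y<\ell$, let $U$ be the component of $\{\sigma>0\}$ adjacent to the real axis. The function $\sigma$ is Lipschitz and vanishes on $\partial U$, so the metric $|dz|/\sigma$ is complete on $U$. This metric is the pullback by $u_2/u_1$ of the hyperbolic metric of the upper half-plane. So $u_2/u_1$ is a covering map from $U$ to the half-plane, and hence injective.

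Since $\lambda>e_0$, Sturm's oscillation theorem shows that $u_2$ has at least two real zeros. Small upper half-discs at these zeros are both mapped onto upper half-neighbourhoods of $0$. This contradicts injectivity.

**Step 3: counting zeros.** By (16) and Rouché's theorem, $A$ has exactly $n+1$ zeros inside $C_n$ for large $n$. At least two are at the origin. We find $n-1$ more in $(-\infty,\lambda_-)$.

By Step 1, $A^2-4P$ has a continuous square root on the closed upper half-plane. Take $\sqrt P>0$ on $(\lambda_+,\infty)$ and put
$$\Phi=\frac{A+\sqrt{A^2-4P}}{2\sqrt P},\qquad\text{so that}\qquad\Phi+\Phi^{-1}=\frac A{\sqrt P}.$$
This function is continuous and nonzero away from $\lambda_\pm$. For a fixed large $n$, (16) lets us choose the sign of the square root so that $\Phi=e^{2\ell\xi}(1+O(1/n))$ on the upper half of $C_n$. Choose a continuous argument of $\Phi$ that is close to $0$ at the right end of this semicircle. It is then close to $(n+\frac14)\pi$ at the left end.

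Follow $\arg\Phi$ along the real axis from right to left.

- For $\lambda>\lambda_+$ we have $\Phi+\Phi^{-1}>-2$, so $\Phi$ is never negative and $|\arg\Phi|<\pi$. Just to the right of $\lambda_+$, $\Phi$ is positive, so $\arg\Phi=0$ there.
- On $(\lambda_-,\lambda_+)$ the number $\Phi+\Phi^{-1}$ is imaginary. So $\Phi$ is imaginary and its argument is constant.
- Near each root $\lambda_*$ of $P$, $\Phi$ is asymptotic to a nonzero constant times $(\lambda-\lambda_*)^{1/2}$ or $(\lambda-\lambda_*)^{-1/2}$, because $A(\lambda_*)\ne0$. Passing above $\lambda_*$ changes the argument by $\pm\pi/2$.

Thus $\arg\Phi\le\pi$ just to the left of $\lambda_-$. Further left, inside $C_n$, it must take each of the $n-1$ values $\frac32\pi,\dots,(n-\frac12)\pi$. At such a point $A/\sqrt P$ is both real and imaginary, so $A=0$.

This accounts for all zeros of $A$. So $N(0)\ne0$ and all zeros of $N$ are negative. Hadamard's theorem gives the product formula, and $A(\lambda_+)>0$ gives $N(0)>0$. ∎

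## 6. The annuli $\mathcal A_{j,k}$

### Construction

Fix $0<k<1$ and $0<\eta<k'^2$. Put $q=q_{k,\eta}$ and
$$v_0=\frac{\operatorname{dn}^2-\eta}{2\omega},\qquad\omega=\sqrt{\eta(k'^2-\eta)(1-\eta)} .$$
Then $v_0>0$ on $\mathbb R$, and the differential equation of $\operatorname{dn}$ gives $2v_0v_0''-v_0'^2+4qv_0^2=1$. So the real and imaginary parts $\psi_1,\psi_2$ of
$$\sqrt{v_0}\,\exp\Big(i\int\frac{dt}{2v_0}\Big)$$
solve $\psi''+q\psi=0$ and have Wronskian $\frac12$.

It follows that $\operatorname{tr}R_0(0)=2\cos(\Theta/2)$, where $\Theta=\int_0^{2K}dt/v_0$. Since $\Theta\to0$ as $\eta\to0$, (T3) shows that $\Theta$ increases from $0$ to $2\pi$ as $\eta$ runs through $(0,k'^2)$. Given $j\ge2$, fix the unique $\eta$ with $\Theta=2\pi/j$.

On the strip $|y|<K'$, the function $v=|\psi_1|^2+|\psi_2|^2$ solves $\Delta\log v=v^{-2}$ and $-v_{zz}/v=q$. It is even in $t$, even in $y$, and $2K$-periodic. Through (1) it defines a minimal immersion $x$ with the corresponding symmetries.

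The curve $y=0$ is planar, with speed $v_0$ and curvature $v_0^{-2}$. Translation by $2K$ acts as a rotation through $2\pi/j$. So this curve closes up after $\tau=2jK$ and is convex. Choose coordinates in which it lies in $\{x_3=0\}$, $E=\mathbf e_3$ along it, and the rotation is about the $x_3$-axis.

**Lemma 10.** *On $(0,K')$ there are smooth functions $\alpha>0$, $\beta$ and $\zeta$ of $y$ such that*
$$w_y=\alpha v+\beta/v,\qquad x+(\beta\nu-E)/\alpha=\zeta\,\mathbf e_3.\tag{21}$$
*The function $v$ is nonconstant on each of these lines, and $\zeta$ increases strictly from $-\infty$ to $+\infty$.*

*Proof.* The meromorphic function $V(z,\tilde z)=\sum_i\psi_i(z)\psi_i(\tilde z)$ is a symmetric bilinear expression in solutions. Such an expression is determined by its diagonal, which here is $V(z,z)=v_0(z)$. So $V$ is invariant under simultaneous translation by $\Lambda$.

For $0<y<K'$, the function $t\mapsto v(t,y)=V(t+iy,t-iy)$ is therefore elliptic. It has at most simple poles, at the two distinct classes $iK'\mp iy$. Its derivative is thus a multiple of $q(t+iy)-q(t-iy)\not\equiv0$. That is,
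$$v_t=\gamma(y)\operatorname{Im}q .$$
Since $v_0'=q'/(4\omega)$, we have $\gamma\sim1/(4\omega y)$ as $y\to0$. At a zero of $\gamma$, (4) would give $\gamma'=2v>0$. So $\gamma$ has no first zero, and $\alpha=1/\gamma$ is positive.

Now (4) reads $v_{ty}=\alpha\,(v^2)_t$, which gives the first equation in (21). By (1), $x+(\beta\nu-E)/\alpha$ is then independent of $t$. By the rotational symmetry it lies on the $x_3$-axis.

Differentiate the second equation in (21) in $y$ and take the component along $T$. This gives $\zeta'x_{3,t}=v_t/\alpha$. The identity $x_{3,z}=-\frac i2v_0(z)$ holds on the real axis, hence everywhere. So $x_{3,t}=\operatorname{Im}q/(4\omega)=\alpha v_t/(4\omega)$, and
$$\zeta'=4\omega/\alpha^2 .$$

On the lines $y=0$ and $y=K'$, away from the poles, we have $\operatorname{Im}q=0$ and $v_t\not\equiv0$. (On the second line $v$ is unbounded.) Hence $\alpha=O(y)$ near $0$ and $\alpha=O(K'-y)$ near $K'$, so $\zeta$ is unbounded at both ends. ∎

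By (21), each line $y=\text{const}\in(0,K')$ lies on a sphere centred at $\zeta(y)\mathbf e_3$ and meets it at a constant angle. Let $\ell$ be the unique zero of $\zeta$.

**Definition.** $\mathcal A_{j,k}$ is the annulus $|y|\le\ell$, $t\in\mathbb R/2jK\mathbb Z$, rescaled so that its boundary lies on $\mathbb S^2$.

It is an immersed capillary minimal annulus, and it depends continuously on $k$.

### The contact angle

**Proposition 11.** *If $\mathcal A_{j,k}$ has property (H), then $\theta<\pi/j$. Along such annuli, $\theta\to\pi/j$ as $k\to1$.*

*Proof.* Rescaling multiplies all spectral parameters by a common factor, so we may use the scale of (T3).

On $[\lambda_-,\lambda_+]$ we have $A^2-4P>0$. By Proposition 9, $A^2=4P$ at $e_0,e_1,e_2$. Hence $e_0<\lambda_-<0<\lambda_+<e_1$, and for a constant $C>0$,
$$\frac{(e_i-\lambda_+)(e_i-\lambda_-)}{e_i^4}=C\,N(e_i)^2,\qquad i=0,1,2.\tag{22}$$

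On $(0,\infty)$ the function $N$ is positive and increasing, while $(\lambda-\lambda_-)/\lambda^2$ is decreasing. So (22) gives $(e_1-\lambda_+)/e_1^2<(e_2-\lambda_+)/e_2^2$. This is equivalent to
$$\frac1{e_1}+\frac1{e_2}>\frac1{\lambda_+}.$$

The entire function $2+\operatorname{tr}R_0$ has order $1/2$. All its zeros are positive, and they include $e_1$ and $e_2$. Its Hadamard product and (10) give
$$
\begin{aligned}
4\ge2+\operatorname{tr}R_0(\lambda_-)
&\ge\Big(2+2\cos\frac\pi j\Big)\Big(1+\frac{|\lambda_-|}{e_1}\Big)\Big(1+\frac{|\lambda_-|}{e_2}\Big)\\
&>\Big(2+2\cos\frac\pi j\Big)\Big(1+\frac{|\lambda_-|}{\lambda_+}\Big)
=4\,\frac{1+\cos(\pi/j)}{1+\cos\theta}.
\end{aligned}
$$
Thus $\theta<\pi/j$.

Now let $k'^2\le\frac12$. Then $|e_0|,e_1\le k'^2\le\frac12\le e_2$, so $|N(e_i)|\le N(e_2)$ for $i=0,1$. By (22), $(e_i-\lambda_+)(e_i-\lambda_-)\le16k'^8$ for these $i$. Hence $e_1-\lambda_+$ and $\lambda_--e_0$ are at most $4k'^4$.

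Write $\eta=k'^2\sin^2\vartheta$ with $0<\vartheta<\pi/2$. By (10),
$$\sin^2\frac\theta2=\frac{-\lambda_-}{\lambda_+-\lambda_-}=\sin^2\vartheta+O(k'^2).$$
In particular $\vartheta$ stays away from $\pi/2$ as $k\to1$.

Use $\operatorname{dn}(t+K)=k'/\operatorname{dn}t$ and substitute $\varphi=\operatorname{am}t$. With $\delta=\sqrt{1-k^2\sin^2\varphi}$,
$$\frac\pi j=\frac\Theta2=\sqrt{1-\eta}\,\sin\vartheta\cos\vartheta\int_{-\pi/2}^{\pi/2}\frac{\delta\,d\varphi}{1-\delta^2\sin^2\vartheta}.$$
As $k\to1$ we have $\delta\to\cos\varphi$ uniformly, so the right side is $2\vartheta+o(1)$. Hence $\theta\to\pi/j$. ∎

## 7. Proof of the theorems

### Every embedded annulus is on the list

Let $\Sigma$ be embedded. By Proposition 7, Propositions 8 and 9 apply.

Since $w_y=0$ on $y=0$, this curve is planar with curvature $v^{-2}$. It is simple, so
$$\int_0^\tau\frac{dt}{v(t,0)}=2\pi.\tag{23}$$
By (6), the real solutions at $\lambda=0$ are the multiples of $\sqrt v\cos\big(\varphi_0+\int dt/(2v)\big)$, $\varphi_0\in\mathbb R$. They are antiperiodic and have one zero per period. By Sturm's oscillation theorem, $0$ is the lowest antiperiodic eigenvalue, and it is double. So the ends of all gaps are positive.

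By Proposition 9, these ends are zeros of $A-2\sqrt P$ in $(\lambda_+,\infty)$. On that interval $A=8\lambda^2N$ is strictly convex, since $N$ has nonnegative Taylor coefficients, and $\sqrt P$ is concave. So there are at most two such zeros, and **there is at most one gap**.

*No gap.* By (T2), $q$ is a real constant, so $v_{ty}=0$ by (4). On $\Gamma_1$ we have $sv_y=v^2-c$, which gives $v_t=0$ there. Hence $v_t\equiv0$, and $v=r\cosh(y/r)$ for some $r>0$. So $\Sigma$ is a piece of a catenoid. By (3), the centre of the ball is fixed by its rotations and by its reflection, so the catenoid is centred at the origin.

*One gap.* By (T2), after translating and rescaling, $q=q_{k,\eta}$. The point $0$ is interior to the spectrum and lies below the gap, so $0<\eta<k'^2$. Also $\tau=2jK$ for some integer $j$, and $\ell<K'$ because $q$ has no poles on $\Sigma$.

Since $R=R_0^j$, formula (20) shows that $S$ is invariant under $R_0$ for generic $\lambda$, and hence at $\lambda=0$. By (19), $v$ is $2K$-periodic. As $|\operatorname{tr}R_0(0)|<2$, an invariant real symmetric form is unique up to a factor. The equation $\Delta\log v=v^{-2}$ fixes this factor. So $v$ is the function $|\psi_1|^2+|\psi_2|^2$ of Section 6.

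By (23), $\Theta=2\pi/j$, and $\Theta<2\pi$ gives $j\ge2$. Compare (3) with (21), using that $v$ is nonconstant on $\Gamma_1$. This shows that the centre of the ball is $\zeta(\ell)\mathbf e_3$. By the reflection symmetry it is also $-\zeta(\ell)\mathbf e_3$. Hence $\zeta(\ell)=0$ and $\Sigma=\mathcal A_{j,k}$.

A symmetry of $\Sigma$ induces an isometry of the flat cylinder that preserves $v$, and conversely. These isometries are generated by $t\mapsto t+2K$, $t\mapsto-t$ and $y\mapsto-y$. So the symmetry group is prismatic of order $4j$.

### Every $\mathcal A_{j,k}$ is embedded

Fix $j$. Let $\mathcal O$ be the set of $k\in(0,1)$ for which $h>0$ and $E_3>0$ on all of $\mathcal A_{j,k}$. It is open. Recall that $x_3=\nu_3=0$ on $y=0$, and that
$$x_{3,y}=vE_3,\qquad\nu_{3,y}=-E_3/v.\tag{24}$$
We use the following observation twice.

$(*)$ *If $c>0$ and $x_3>0>\nu_3$ on $\Gamma_1$, then $E_3>0$ everywhere.*

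Indeed, $sE_3=x_3-c\nu_3>0$ on $\Gamma_1$, and $vE_3$ is harmonic and even in $y$.

*The set $\mathcal O$ is nonempty.* By (T4) and the classification just proved, some $\mathcal A_{j,k}$ is embedded. Propositions 7 and 11 give $c>0$, and Lemma 6 gives $h>0$. Embeddedness and the reflection symmetry give $x_3>0$ for $y>0$.

At a point with $0<y\le\ell$ and $\nu_3=0$, (21) gives $E_3=\alpha(x_3-\zeta)>0$, so $\nu_{3,y}<0$. This inequality also holds on $y=0$. Hence $\nu_3<0$ for $y>0$, and $(*)$ gives $k\in\mathcal O$.

*The set $\mathcal O$ is closed in $(0,1)$.* At a limit point we have $h\ge0$ and $E_3\ge0$. By (2) and (3), $h$ is superharmonic and nonconstant, so $h>c$ in the interior. Lemma 4 and Proposition 11 give $c>0$, so $h>0$. By (24), $x_3>0>\nu_3$ on $\Gamma_1$, and $(*)$ applies.

Hence $\mathcal O=(0,1)$. For every $k$, the radial projection $\Pi=x/|x|$ is therefore a local diffeomorphism, and $x_3>0>\nu_3$ for $y>0$.

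Use $\Pi$ to pull back to the annulus $\{y\ge0\}$ the gradient of the height function on $\mathbb S^2$. This field points inward along $y=0$. It points outward along $\Gamma_1$, because there $d\Pi(E)\perp d\Pi(T)$ and
$$\langle d\Pi(E),\mathbf e_3\rangle=E_3-sx_3=c^2E_3-sc\,\nu_3>0 .$$
Any zero of the field has index $+1$, so by the Poincaré–Hopf theorem there are none.

Every point of $\{y\ge0\}$ therefore lies on a trajectory starting on $y=0$, and $\Pi$ maps each trajectory injectively into a meridian. Also $\Pi$ maps the convex curve $y=0$ bijectively onto the equator. So $\Pi$ is injective on $\{y\ge0\}$, with image in the upper hemisphere. By reflection, $\mathcal A_{j,k}$ is embedded.

### Conclusion

The centred catenoids are clearly embedded and capillary. Every $\mathcal A_{j,k}$ is embedded, so it has property (H), and Proposition 11 gives the statements about its angle. This proves Theorem 2.

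Every non-rotational example has $\theta<\pi/j\le\pi/2$. The angle of $\mathcal A_{2,k}$ is continuous in $k$ and tends to $\pi/2$ as $k\to1$. This proves Theorem 1. ∎
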